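\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\ov}{\overline}
\newcommand{\kro}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\begin{document}

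\title[Algebraic independence of twisted central values]{Forms of half-integral weight: skein relations and the algebraic independence of twisted central values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Half-integral weight forms, Hecke algebras, quadratic twists, central values}
\subjclass[2020]{Primary: 11F37; Secondary: 11F33, 11F67, 11F80}

\begin{abstract}
We prove that the central values of the quadratic twists of distinct newforms of $2$-power level and trivial character are algebraically independent functions of the discriminant, as soon as the root numbers are $+1$. The number of newforms and their even weights are arbitrary. We deduce this from a $2$-adic density theorem for the Fourier coefficients of cusp forms of half-integral weight. The proof rests on two relations, valid at every level, that describe how inertia acts on such forms after division by $2$ and by $4$. We use them to interpolate the coefficients at square-free integers by $2$-adic analytic functions.
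\end{abstract}
\maketitle

\section{Introduction}
Waldspurger \cite{W1} showed that the central values $L(f\otimes\chi_D,k)$ of the quadratic twists of a newform $f$ of weight $2k$ are essentially the squares of the Fourier coefficients of a form of weight $k+1/2$. Newform theories such as those of Kohnen \cite{Kohnen} and of Baruch and Purkait \cite{B-P} locate this form and show that its Hecke eigenvalues determine it. The Hecke operators, however, do not relate its coefficients at different square-free integers. It is natural to ask whether the coefficients of different eigenforms satisfy any relation at all as functions of a square-free integer.

Luo and Ramakrishnan \cite{L-R} proved that the twisted central values determine the newform. The moment methods behind such results are at present limited to the second moment \cite{Li}. Even the question of whether a product of two of these functions can vanish identically was listed as open by Hoffstein and Kontorovich \cite{H-K}. For elliptic curves that question is now settled by Goldfeld's conjecture, through the work of Smith \cite{Smith2}, OpenAI \cite{OpenAI} and Burungale--Tian \cite{B-T}; see \cite{Sim}. Non-vanishing theorems exclude only monomial relations.

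In this paper we exclude all polynomial relations for newforms of $2$-power level. Let $f_1,\dots,f_m$ be distinct newforms of weights $2k_i$, trivial character and $2$-power level. Let $D$ run over the fundamental discriminants of a fixed sign in a fixed class of $\Q_2^\times/\Q_2^{\times2}$, and assume that all the twists have root number $+1$. We show (Theorem~\ref{thm:main}) that
\[
D\longmapsto L(f_i\otimes\chi_D,k_i),\qquad i=1,\dots,m,
\]
\emph{are algebraically independent over $\C$}. This applies, for instance, to all the eigenforms of level one and weight divisible by $4$ at once. It follows from a stronger statement (Theorem~\ref{thm:dense}): the coefficient vectors of independent half-integral weight forms at square-free $n\equiv r\pmod 8$ are dense in a non-empty open subset of projective space over $\Q_2$, and in the whole space when $r\equiv\pm1$. At arbitrary level we do not obtain algebraic independence. There we prove that finitely many cusp forms, which need not be eigenforms, have a common non-zero square-free coefficient (Theorem~\ref{thm:any}), and we apply this to the minus space of \cite{B-P}.

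Modulo $2$ a form of half-integral weight is a form of integral weight, so that its coefficients are governed by a Galois representation. This was used by Serre \cite{Serre} and by Ono and Skinner \cite{O-S}; see \cite{Mahl} for recent work on divisibility by higher powers of $2$. To see further binary digits we study, in the spirit of \cite{B-P}, the relations among the local operators at a prime $q$, but we keep track of $2$-adic integrality. If primes are viewed as knots \cite{Morishita}, the resulting formulas (Theorems~\ref{thm:skein1} and~\ref{thm:skein2}) describe the effect of changing a crossing, and so we call them skein relations. The analogy plays no part in the proofs. The idea of reaching higher digits through iterated differences over a cube of twists is due to Smith \cite{Smith1} in the setting of Selmer groups, and interpolation over families of quadratic twists also appears in \cite{OpenAI, B-T}. We use neither Selmer groups nor Euler systems. Our last step is modelled on Skolem's $p$-adic method.

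\section{Preliminaries and Notation}
We follow Shimura \cite{Shimura} for forms of half-integral weight and write $h(n)$ for the $n$-th Fourier coefficient of $h$. The spaces of cusp forms on $\Gamma_1(M)$ and on $\Gamma_0(M)$ have bases with integer coefficients \cite{S-S}. We put $U_dh(n)=h(dn)$ and $V_dh(n)=h(n/d)$. If $\psi$ is periodic, then $\psi h$ is the form with coefficients $\psi(n)h(n)$. We let $\N=\{0,1,\dots\}$.

Let $S$ be a finite set of primes containing $2$. Consider the finite $\Q_2$-linear combinations of cusp forms with rational coefficients, of any weights $k+1/2\ge3/2$, on groups $\Gamma_1(M)$ with $M$ composed of primes in $S$. Let $\cF_S$ be the $\Z_2$-module of those combinations whose coefficients lie in $\Z_2$ and are supported on integers prime to $S$.

For a prime $\ell\notin S$, let $[\ell]$ act on forms of weight $k+1/2$ and character $\chi$ by $\chi(\ell)\kro{-1}{\ell}^k\ell^k$. Shimura's Hecke operator is then
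\begin{equation}\label{eq:hecke}
T_{\ell^2}h(n)=h(\ell^2n)+\ell^{-1}\kro{n}{\ell}([\ell]h)(n)+\ell^{-1}([\ell]^2h)(n/\ell^2).
\end{equation}
For a prime $q\ne\ell$, and $\psi$ of period prime to $\ell$, we have
\begin{equation}\label{eq:comm}
[\ell]U_q=\kro{q}{\ell}U_q[\ell],\qquad T_{\ell^2}U_q=U_qT_{\ell^2},\qquad [\ell](\psi h)=\psi(\ell^2\,\cdot)\,[\ell]h .
\end{equation}

Let $G=\Gal(\ov\Q/\Q)$. We evaluate periodic functions on $G$ through the cyclotomic character. For an odd prime $q$ define $\nu_q(n)\in\{0,1\}$ by $\kro nq=1-2\nu_q(n)$ for $q\nmid n$. We denote by $\phi_q\in G$ an arithmetic Frobenius element. We denote by $\tau_q$ an inertia element in the same decomposition group with $\nu_q(\tau_q)=1$; such elements generate the inertia group. We say that $\phi_\ell$ is \emph{close} to $x\in G$ if they agree in a finite quotient of $G$ that is large enough for the finitely many forms and fields under discussion. Such primes $\ell$ exist by Chebotarev's theorem.

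\begin{lem}\label{lem:mod2}
There are commuting operators $t(x)$, $\det(x)$ $(x\in G)$ on $\cF_S/2\cF_S$, generating an $\F_2$-algebra $\T$, with the following properties.
\begin{enumerate}
\item They satisfy all identities with integer coefficients that hold for traces and determinants of two-dimensional representations, and $t(c)=0$ for complex conjugation $c$.
\item For each $h$ the module $\T h$ is finite, and on it $t$ and $\det$ factor through a finite quotient of $G$ unramified at the primes outside $S$.
\item For $\ell\notin S$ we have $[\ell]\equiv\det(\phi_\ell)$ and $T_{\ell^2}\equiv t(\phi_\ell)^2$. Moreover $U_\ell h\equiv t(\phi_\ell)h$ on the integers prime to $\ell$.
\item Put $\lambda(h)=h(1)\bmod2$. For $n$ prime to $S$ we have $h(n)\equiv\lambda(t_nh)$, where $t_n$ is multiplicative in $n$, $t_\ell=t(\phi_\ell)$ and $t_{\ell^{j+1}}=t_\ell t_{\ell^j}+\det(\phi_\ell)t_{\ell^{j-1}}$.
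\item For $S\subset S'$ the restriction map $\cF_S/2\cF_S\to\cF_{S'}/2\cF_{S'}$ is injective and commutes with $t$ and $\det$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\theta\equiv1\pmod2$ be the standard theta series. Then $h\theta\equiv h$ lies in a finite sum of spaces $S_w(\Gamma_1(M),\Q_2)$ of integral weights $w\ge2$. On this sum, Deligne's representations \cite{Deligne} give continuous operator-valued functions $t,\det$ on $G$ with $t(\phi_\ell)=T_\ell$ and $\det(\phi_\ell)=\ell^{w-1}\langle\ell\rangle$. For $F$ in this sum we have
\[
(t(x)F)(n)=\lim_{\phi_\ell\to x,\ \ell\nmid n}F(\ell n),\qquad (\det(\phi_\ell)F)(n)=(T_\ell^2F)(n)-F(\ell^2n)\quad(\ell\nmid n).
\]
So these operators preserve integrality, and modulo $2$ they commute with restriction to the integers prime to a given set. Multiplying by $\theta$ again and restricting, we see that they preserve $\cF_S/2\cF_S$. Since $([\ell]h)\theta=\pm\det(\phi_\ell)(h\theta)$, the operators $[\ell]$ and $T_{\ell^2}$ preserve $\cF_S$. Now (1)--(4) follow from \eqref{eq:hecke} and the theory in integral weight. Finally, by Chebotarev's theorem and $\det(\phi_\ell)=t_\ell^2+t_{\ell^2}$, the $t_n$ with $n$ prime to $S'$ span the image of $\T$ in $\End(\T h)$. Together with (4) this gives (5).
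\end{proof}

Let $\cF=\varinjlim\cF_S$. Thus identities in $\cF$ hold on the integers prime to all the primes in play. We call $h\in\cF$ \emph{unramified at $q$} if $h\in\cF_S$ for some $S\not\ni q$. By (5), this property is preserved under division by $2$. \emph{Every equation involving $t$ or $\det$ is understood modulo $2$.}

We extend $t$ linearly to the group ring $\T[G]$ and put $x^*=\det(x)x^{-1}$. Inside a trace we may replace $x+x^*$ by $t(x)$, so
\begin{equation}\label{eq:CH}
t(1)=0,\qquad t(x)t(z)=t(xz)+t(xz^*),\qquad t(x^2)=t(x)^2 .
\end{equation}
By Lemma~\ref{lem:mod2}(3) we have $t(x)(\psi h)=\psi(x\,\cdot)\,t(x)h$ for $x\in G$. By \eqref{eq:comm}, $\det(x)$ commutes with multiplication by $\nu_q$. In particular, if $h$ is unramified at $q$ and $N=\tau_q-1$, then
\begin{equation}\label{eq:twist}
t(xN)h=0,\qquad t(xN)(\nu_qh)=t(x)h .
\end{equation}

\section{Skein relations}
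\subsection{Division by $2$}
Let $h\in\cF_S$ and $q\notin S$. Choose $h^\flat\in\cF_S$ with $U_qh\equiv h^\flat\pmod2$ in $\cF$, and put
\[
\tilde h=\tfrac12(U_qh-h^\flat)\in\cF .
\]
This form is ramified at $q$ in general, and its ramification can be computed.

\begin{thm}\label{thm:skein1}
Let $\phi=\phi_q$, $\tau=\tau_q$ and $N=\tau-1$. Then $t(\tau)\tilde h=(1+\det\tau)\tilde h$, and
\[
t(xN)\,\tilde h=t(x\phi^*)\,h\qquad\text{for all }x\in G .
\]
\end{thm}
\begin{proof}
On cusp forms of integral weight on $\Gamma_1(Mq)$, $q\nmid M$, we have
\begin{equation}\label{eq:local}
t(\tau)=1+\det\tau,\qquad t(x\phi^*N)=t(xN)U_q .
\end{equation}
It is enough to check this on the forms coming from a single newform, with Galois representation $\rho$. If its level is prime to $q$, then $\rho(N)=0$. Otherwise $U_q$ acts by a scalar $a_q$, and by \cite{Carayol} $\rho$ has at $q$ an unramified one-dimensional quotient on which $\phi$ acts by $a_q$. The image of $\rho(N)$ lies in the kernel of this quotient, and on that line $\phi^*$ acts by $a_q$. This proves \eqref{eq:local}.

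The form $F=\frac12(U_qh+V_q[q]h-h^\flat)$ has level $Mq$. All its coefficients are integral, including those at multiples of $q$, and its image in $\cF$ is $\tilde h$. By \eqref{eq:hecke}, the image of $U_qF$ in $\cF$ is
\[
q^{-1}\nu_q[q]h-\tfrac12\bigl(U_qh^\flat-h^{\flat\flat}\bigr),\qquad h^{\flat\flat}=T_{q^2}h+(1-q^{-1})[q]h\in\cF_S .
\]
Applying \eqref{eq:local} to $F\theta$ and using \eqref{eq:twist}, we obtain the first assertion and
\begin{equation}\label{eq:rec}
t(x\phi^*N)\tilde h=\det(\phi)t(x)h+t(xN)\widetilde{h^\flat}.
\end{equation}

Put $D(x)h=t(xN)\tilde h+t(x\phi^*)h$. Changing $h$ or $h^\flat$ by an element of $2\cF_S$ changes $\tilde h$ modulo $2$ by a form unramified at $q$. So $D(x)$ is a well-defined additive map $\cF_S/2\cF_S\to\cF/2\cF$. Let $T=t(\phi)$. By \eqref{eq:rec} and \eqref{eq:CH} we have $D(x\phi^*)=D(x)T$. The Cayley--Hamilton identity for $\phi^*$ then gives, for $D=D(x)$,
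\[
DT^2=TDT+\det(\phi)D .
\]
On any finite set of forms $T^2$ is the reduction of some $T_{\ell^2}$ with $\ell\ne q$. Hence $T^2$ commutes with $D$, by \eqref{eq:comm}. Thus $C=TD+DT$ commutes with $T$, and $\det(\phi)D=TC$. It follows that $\det(\phi)C=T(TC+CT)=0$. So $C=0$, and therefore $D=0$.
\end{proof}

\subsection{Division by $4$}\label{sec:split}
Fix a finite set $W\subset\cF_S$ and let $V\subset\cF_S/2\cF_S$ be the finite $\T$-module that it generates. Let $\cL$ be the lattice of elements of $\cF_S$ of level $M$ and bounded weight. Here $M$ is divisible by $8$ and by all primes in $S$, and we take $M$ and the bound so large that $\cL$ contains $W$ and lifts of all elements of $V$. Let $\cL_0\subset\cL$ be the inverse image of $V$.

The operators $T_{\ell^2}$ are simultaneously diagonalizable. By the Shimura correspondence \cite{Shimura, Niwa, Cipra}, their eigenvalues are traces of Frobenius in two-dimensional $2$-adic representations unramified outside $S$. So there is a finite Galois extension $K_0\supset\Q(\mu_M)$ of $\Q$, unramified at the primes outside $S$, such that $t(x)$ on $\cL/2\cL$ depends only on $x|_{K_0}$, and
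\begin{equation}\label{eq:K0}
[\ell]\equiv1,\quad T_{\ell^2}\equiv2\pmod{8\End\cL}\qquad\text{if $\ell$ splits completely in $K_0$.}
\end{equation}
Let $K$ be the maximal Galois extension of $K_0$ of exponent dividing $4$ that is unramified at the primes outside $S$. Its Galois group is a finitely generated pro-$2$ group, and so it is finite by Sanov's theorem on groups of exponent $4$ \cite[\S18.3]{Hall}. The field $K$ is Galois over $\Q$.

We call $q\notin S$ a \emph{split prime} if it splits completely in the ray class field of $K$ of modulus $M\infty$. The prime of $K$ singled out by $\phi_q$ then has a generator $\pi$ that is a square at all places above $S$ and $\infty$. For a prime $\mathfrak p\nmid 2q$ of $K$, let $[\pi/\mathfrak p]$ be $0$ or $1$ according as $\pi$ is or is not a square modulo $\mathfrak p$.

\begin{lem}\label{lem:recip}
Let $q$ be a split prime and $p\notin S\cup\{q\}$ a prime. Let $h,h^\flat\in\cL$ with $h_p=\frac12(U_ph-h^\flat)\in\cF$. Then for $z\in G$
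\[
t(z(\phi_q-1))\,h_p=\sum_{\mathfrak p\mid p}[\pi/\mathfrak p]\;t(z\phi_{\mathfrak p}^*)\,h,
\]
where $\phi_{\mathfrak p}\in\Gal(K/\Q)$ is the Frobenius of $\mathfrak p$. In particular $t(\phi_q)h_p=\nu_q(p)h^\flat$.
\end{lem}
\begin{proof}
Let $Z$ be the open normal subgroup of those $\alpha\in G$ with $t(x\alpha)h_p=t(x)h_p$ for all $x$. If $\alpha$ fixes $K_0$, then $t(\alpha)^2h_p=0$ and $\det(\alpha)^2h_p=h_p$ by \eqref{eq:comm} and \eqref{eq:K0}. So $\alpha^4\in Z$ by \eqref{eq:CH}. Hence $\Gal(\ov\Q/K)\subset HZ$, where $H$ is the normal subgroup generated by inertia at $p$.

Put $\psi_z(\alpha)=t(z(\alpha-1))h_p$, so that $\psi_z(\alpha\beta)=\psi_z(\alpha)+\psi_{z\alpha}(\beta)$. By Theorem~\ref{thm:skein1}, $\psi_z(\tau_p)=t(z\phi_p^*)h$ for every decomposition group at $p$, and this depends only on $zH$. Therefore $\psi_z$ is a homomorphism on $HZ$. Its restriction to $\Gal(\ov\Q/K)$ has exponent $2$ and is unramified outside $S\cup\{p\}$. Artin reciprocity for the principal idele $\pi$ gives the formula. For the last assertion take $z=1$ and note that $\sum_{\mathfrak p}[\pi/\mathfrak p]\equiv\nu_p(q)=\nu_q(p)$, since $\pi$ has norm $q\equiv1\pmod 4$.
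\end{proof}

\begin{thm}\label{thm:skein2}
Let $q$ be a split prime, $\tau=\tau_q$ and $N=\tau-1$.
\begin{enumerate}
\item There is $s_q\in\T$ such that for $h\in\cL_0$ the form $\frac12U_qh$ lies in $\cF$ and is congruent to $s_qh+\nu_qh$ modulo $2$.
\end{enumerate}
Let $h_s\in\cL_0$ lift $s_qh$ and put $h''=\frac14U_qh-\frac12(\nu_qh+h_s)\in\cF$. Then
\begin{enumerate}\setcounter{enumi}{1}
\item $t(\tau)h''=(1+\det\tau)h''=\frac12U_qh$,
\item $t(xN)\,t(zN)\,h''=t(xz^*)\,h$ for all $x,z\in G$.
\end{enumerate}
\end{thm}
\begin{proof}
We first prove (1). For $h\in\cL$ we have $U_qh\equiv t(1)h=0$. So $s(h)=\frac12U_qh+\nu_qh$ defines an additive map $s:V\to\cF/2\cF$. It commutes with $\det$ by \eqref{eq:comm}. Given $x\in G$, choose $p$ with $\phi_p$ close to $x$ and write $U_ph=h^\flat+2h_p$ with $h^\flat\in\cL_0$. By Lemma~\ref{lem:recip},
\[
t(x)\tfrac12U_qh=\tfrac12U_qh^\flat+U_qh_p=\tfrac12U_qh^\flat+\nu_q(x)h^\flat .
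\]
Also $t(x)(\nu_qh)=\nu_qh^\flat+\nu_q(x)h^\flat$. So $s$ is $\T$-linear. By Lemma~\ref{lem:mod2}(4), every linear form on $V$ has the shape $h\mapsto\lambda(Th)$ with $T\in\T$. Choose $s_q\in\T$ with $\lambda\circ s=\lambda\circ s_q$. The image of $s-s_q$ is a $\T$-module killed by $\lambda$, and hence is zero.

We now prove (2). Let $q\nmid n$ and abbreviate $h=h(n)$, $h_s=h_s(n)$, $\nu=\nu_q(n)$. By \eqref{eq:hecke} and \eqref{eq:K0} we have, modulo $8$,
\[
h(q^2n)\equiv(1+2\nu)h,\qquad h(q^{i+2}n)\equiv2h(q^in)-h(q^{i-2}n)\quad(i\ge1).
\]
So for $i=-1,0,1,2,\dots$ the sequence $h(q^in)$ modulo $4$ is the periodic repetition of
\[
0,\quad h,\quad 2(\nu h+h_s),\quad (1+2\nu)h ,
\]
and $h_s(q^in)$ modulo $2$ is $0,h_s,0,h_s,\dots$. Checking the four residues of $i$ modulo $4$, we find that all coefficients of
\[
F=\tfrac14\bigl((U_q-U_q^2+1-V_q)h-2(1+V_q)h_s\bigr)
\]
are integral, and that $F(n)\equiv h''(n)\pmod2$. Since $F$ has level $Mq$, \eqref{eq:local} gives $t(\tau)h''=(1+\det\tau)h''$. If $\phi_\ell$ is close to $\tau$, then $\ell$ splits in $K_0$ and $\kro q\ell=-1$. Thus $([\ell]-1)h''\equiv\frac12U_qh\pmod 2$ by \eqref{eq:comm} and \eqref{eq:K0}.

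For (3), take $p$, $h^\flat$, $h_p$ as in the proof of (1) and put $e=\nu_q(p)$. Since $\nu_q(pn)=e+(1-2e)\nu_q(n)$, we find that up to a form unramified at $q$
\[
U_ph''=(h^\flat)''+\tfrac12(U_qh_p-eh^\flat)+e\nu_qh^\flat-(1-2e)\nu_qh_p .
\]
We apply $t(zN)$. By Theorem~\ref{thm:skein1} and Lemma~\ref{lem:recip}, the second term gives
\[
t(z\phi_q^*)h_p=t(z\phi_q)h_p+e\,t(z)h^\flat.
\]
By \eqref{eq:twist}, the last two terms give $e\,t(z)h^\flat+t(z)h_p$. Using Lemma~\ref{lem:recip} again,
\begin{equation}\label{eq:sum}
t(zN)t(x)h''=t(zN)(h^\flat)''+\sum_{\mathfrak p\mid p}[\pi/\mathfrak p]\,t(z\phi_{\mathfrak p}^*)h .
\end{equation}

Now compare \eqref{eq:sum} for $x$ and for $x\tau$. These elements agree on $K$, so we may use the same $h^\flat$. The primes $\mathfrak p$ correspond to the orbits of $x$ on the embeddings $\iota:K\to\ov\Q$, with $\phi_{\mathfrak p}=\iota^{-1}x\iota$. Let $f$ be the order of $x$ on $K$. Then $[\pi/\mathfrak p]=1$ exactly when $x^f$ moves the pairs $(\iota,\pm\sqrt{\iota\pi})$. The element $\tau$ interchanges the two pairs with $\iota=\mathrm{id}$ and fixes all the others, because $q$ splits completely in $K$. So passing from $x$ to $x\tau$ changes the symbol only for the orbit of $\mathrm{id}$, where $\phi_{\mathfrak p}=x$. The difference of the two equations is $t(zN)t(xN)h''=t(zx^*)h=t(xz^*)h$.
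\end{proof}

\begin{remark}
The operator $s_q$ plays the role of the spin of a prime \cite{FIMR}. We have no control over it. In the next section we eliminate it by the pigeonhole principle.
\end{remark}

\section{Multipliers}
In this section $W\subset\cF_S$ is a finite set, and $M$ is any multiple of $4\prod_{p\in S}p$ composed of primes in $S$. We construct operators that are congruent to the identity modulo $2$, on a set defined by Legendre symbols, and whose next digit we can prescribe.

\begin{lem}\label{lem:chain}
There are distinct primes $q_1,\dots,q_r\equiv1\pmod M$ with the following property. Put $q=q_r$, $\tau=\tau_q$, $N=\tau-1$, $N^*=\tau^*-1$ and
\[
\eta=\nu_{q_1}\cdots\nu_{q_{r-1}},\qquad P=2^{-r}\eta\,U_{q_1\cdots q_r}.
\]
Then for $h\in W$ we have $Ph=\eta(1-\nu_q)h+2Rh$ with $Rh\in\cF$, and for $u,v\in G$
\begin{gather}
t(\tau)Rh=(1+\det\tau)Rh=\eta(1-\nu_q)h,\label{eq:R1}\\
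t(uNvN)Rh=t(uv^*)\,\eta h,\qquad t(uN^*v^*N^*)Rh=t(uv)\,\eta h.\label{eq:R2}
\end{gather}
\end{lem}
\begin{proof}
We use the notation of Section~\ref{sec:split}, enlarging $M$ if necessary. Call $q_1,q_2,\dots$ a \emph{chain} if $q_1$ is a split prime and $\phi_{q_{j+1}}$ is close to $\tau_j=\tau_{q_j}$. Then every $q_j$ is split, $\nu_{q_j}(q_{j+1})=1$, and $\nu_{q_i}(q_{j+1})=0$ for $i<j$. Let $\eta_j$, $P_j$, $N_j$ be defined as in the statement from $q_1,\dots,q_j$. Define $a_j,b_j\in\T$ by
\[
\begin{pmatrix}a_j\\ b_j\end{pmatrix}=A_j\cdots A_1\begin{pmatrix}1\\1\end{pmatrix},\qquad A_i=\begin{pmatrix}s_{q_i}+1&1\\1&0\end{pmatrix}.
\]
For $h\in\cL_0$, let $h_a,h_b\in\cL_0$ lift $a_jh,b_jh$. We claim that
\[
P_jh=\eta_j(h_a+\nu_{q_j}h_b)+2R_j
\]
with $R_j\in\cF$, and that
\begin{equation}\label{eq:ind}
t(\tau_j)R_j=(1+\det\tau_j)R_j=P_jh,\qquad t(xN_j)t(zN_j)R_j=t(xz^*)\,\eta_jh_b .
\end{equation}
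By \eqref{eq:twist}, the claim does not depend on the choice of lifts. For $j=1$ it is Theorem~\ref{thm:skein2}.

Assume the claim for $j$, and put $q'=q_{j+1}$ and $R'=(1-\nu_{q_j})R_j$. Since $P_{j+1}=\frac12\nu_{q_j}U_{q'}P_j$ and $U_{q'}\nu_{q_j}=(1-\nu_{q_j})U_{q'}$, we have
\[
P_{j+1}h=\eta_{j+1}\tfrac12U_{q'}h_a+U_{q'}R',\qquad U_{q'}R'\equiv\nu_{q_j}t(\tau_j)R_j\equiv\eta_{j+1}(h_a+h_b).
\]
Hence
\[
P_{j+1}h=\eta_{j+1}\bigl((h_a)_s+h_a+h_b+\nu_{q'}h_a\bigr)+2\bigl(\eta_{j+1}h_a''+\widetilde{R'}\bigr),
\]
where $h_a''$ and $\widetilde{R'}=\frac12(U_{q'}R'-\eta_{j+1}(h_a+h_b))$ are formed at $q'$. By Theorem~\ref{thm:skein1}, both $t(\tau_{j+1})$ and $1+\det\tau_{j+1}$ send $\widetilde{R'}$ to $U_{q'}R'$, while $t(xN_{j+1})t(zN_{j+1})$ kills it. Together with Theorem~\ref{thm:skein2} for $h_a''$, this proves the claim for $j+1$.

The matrices $A_i$ act invertibly on the finite set $V^2$. So in a long chain some product $A_j\cdots A_{i+1}$ with $i<j$ acts as the identity. We may choose the chain so that each of its segments is again a chain, as this involves only finitely many forms at each step. Replace it by $q_{i+1},\dots,q_j$. Then we may take $h_a=h$ and $h_b=-h$ at the last step, and \eqref{eq:ind} gives \eqref{eq:R1}.

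For $2\times2$ matrices we have $t(uN)t(vN)=t(uNvN)+\det(N)t(uv^*)$, and $\det N=1+t(\tau)+\det\tau$ kills $Rh$. So \eqref{eq:ind} gives the first formula in \eqref{eq:R2}. Inside a trace $N^*=N+t(\tau)$, so
\[
t(uN^*v^*N^*)=t(uNv^*N)+t(\tau)\bigl(t(v^*uN)+t(uv^*N)\bigr)+t(\tau)^2t(uv^*).
\]
The last two terms kill $Rh$ by \eqref{eq:R1} and \eqref{eq:twist}. This gives the second formula.
\end{proof}

A \emph{multiplier} for $(W,M)$ is an operator $Q=2^{-e}\varepsilon U_d$, $e\ge1$, with the following properties. The integer $d$ is a square-free product of primes $\equiv1\pmod M$. The function $\varepsilon$ is the indicator of a set of prescribed Legendre symbols at some of these primes. Finally,
\[
\partial h:=\tfrac12(Qh-\varepsilon h)\in\cF\qquad\text{for all }h\in W .
\]
Suppose that $Q_1,Q_2,\dots$ are chosen successively, and that after each choice we add the new primes to $S$ and $M$ and add the forms $\partial_ih$ $(h\in W)$ to $W$. By quadratic reciprocity, the operators $Q_i,\varepsilon_i$ commute with $Q_j,\varepsilon_j$ for $i\ne j$. Using subscripts $I$ for products over a finite set of indices, we therefore have
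\begin{equation}\label{eq:binom}
Q_Ih=\sum_{J\subset I}2^{|J|}\varepsilon_{I\setminus J}\,\partial_Jh,\qquad \partial_Jh\in\cF,
\end{equation}
for $h$ in the original set $W$.

Let $\widetilde G\subset\T[G]$ be the group of elements $\det(y)x$ with $x,y\in G$. We put $\nu_q(\det(y)x)=\nu_q(x)$, so that $\nu_q(x^*)=\nu_q(x)$.

\begin{prop}\label{prop:step}
Let $v\in G$. Let $\mathcal U$ be a finite set of pairs $(u,w)\in\widetilde G^2$ such that, for each odd prime $q$, the value $\nu_q(uw)$ is the same for all pairs. Then there are a multiplier $Q=2^{-e}\varepsilon U_d$ for $(W,M)$ and products $\xi,\alpha,\beta$ of inertia elements at primes dividing $d$ with the following property. If $v_1=\alpha v\beta$, then $\varepsilon(\xi uv_1w)=1$ and
\[
\lambda\bigl(t(\xi uv_1w)\,\partial h\bigr)=\lambda\bigl(t(uv^*w)\,h\bigr),\qquad
\lambda\bigl(t(\xi uv_1^*w)\,\partial h\bigr)=\lambda\bigl(t(uvw)\,h\bigr)
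\]
for all $(u,w)\in\mathcal U$ and $h\in W$.
\end{prop}
\begin{proof}
Take $P$, $R$, $q$, $\tau$, $\eta$ from Lemma~\ref{lem:chain} and put $\varepsilon=\eta(1-\nu_q)$. Choose a product $\xi$ of inertia elements at $q_1,\dots,q_r$ such that $\varepsilon(\xi uvw)=1$. For $y\in\widetilde G$ and an operator $E$ write
\[
\{y,E\}=\lambda\bigl(t(\xi uyw)\,Eh\bigr),
\]
viewed as an $\F_2$-valued function on $\mathcal U\times W$. By \eqref{eq:R2},
\begin{equation}\label{eq:four}
\{v,R\}+\{\tau v\tau,R\}+\{\tau v,R\}+\{v\tau,R\}=\lambda(t(uv^*w)h).
\end{equation}
If each of the four words $y$ is replaced by $y^*$, the sum is $\lambda(t(uvw)h)$. We shall realize the four terms by four multipliers.

First, $Q^0=(1-\nu_q)P$ is a multiplier with $\partial^0=(1-\nu_q)R$. Hence
\begin{equation}\label{eq:even}
\{y,\partial^0\}=\{y,R\}\qquad\text{for }y=v,\ \tau v\tau,\ v^*,\ (\tau v\tau)^* .
\end{equation}

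Next consider $\nu_qRh=\frac12\nu_qPh$. By \eqref{eq:R1}, it is fixed by $\det\tau$ and is sent to $\varepsilon h$ by $t(\tau)$. Choose a new prime $q'$ with $\phi_{q'}$ close to $\tau^{-1}$, and put $\tau'=\tau_{q'}$. Then $Q^1=\frac12U_{q'}\nu_qP$ is a multiplier with the same $\varepsilon$, and $\partial^1h=\frac12(U_{q'}(\nu_qRh)-\varepsilon h)$. Theorem~\ref{thm:skein1} gives
\[
t(x(\tau'-1))\,\partial^1h=t(x\tau)(\nu_qRh).
\]
Adding $t(x)$ times the case $x=1$ of this formula, we also get $t(x(\tau'^*-1))\partial^1h=t(x\tau^*)(\nu_qRh)$. Therefore
\begin{equation}\label{eq:odd}
\{\tau'v,\partial^1\}=\{v,\partial^1\}+\{\tau v,R\},\qquad \{v\tau',\partial^1\}=\{v,\partial^1\}+\{v\tau,R\},
\end{equation}
and the same holds with every word starred.

We repeat this construction indefinitely, each time enlarging $S$, $M$ and $W$ for both $Q^0$ and $Q^1$. The symbols in \eqref{eq:four}--\eqref{eq:odd} are functions on the original finite set $\mathcal U\times W$. So there are four repetitions, which we number $1,2,3,4$, for which all these symbols agree. Put
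\[
Q=Q^0_1Q^0_2Q^1_3Q^1_4,\qquad \xi=\xi_1\xi_2\xi_3\xi_4,\qquad \alpha=\tau_2\tau'_3,\qquad \beta=\tau_2\tau'_4 .
\]
All four indicator functions take the value $1$ at $\xi uv_1w$. The form $\partial_ih$ is unramified at the primes of the other three repetitions. So by \eqref{eq:binom}, $Q$ is a multiplier and
\[
\lambda\bigl(t(\xi uv_1w)\partial h\bigr)=\{v,\partial^0\}+\{\tau v\tau,\partial^0\}+\{\tau'v,\partial^1\}+\{v\tau',\partial^1\}.
\]
By \eqref{eq:even} and \eqref{eq:odd}, this is the left side of \eqref{eq:four}. The formula for $v_1^*$ follows in the same way from the starred identities.
\end{proof}

\section{$2$-adic interpolation of Fourier coefficients}
Let $\bh=(h_1,\dots,h_m)\in\cF_S^m$ and $\sigma\in G$. Let $n_\sigma\in\prod_{p\in S}\Z_p^\times$ be the cyclotomic character of $\sigma$. Define $\cX(\bh,\sigma)\subset\Q_2^m$ to be the closed set of all limits
\[
\lim_{i\to\infty}2^{-e_i}\,\bh(n_i),
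\]
where the $n_i$ are distinct square-free integers prime to $S$, with $n_i\to n_\sigma$ and $e_i\to\infty$. We use multi-index notation, and $1_B\in\N^s$ denotes the indicator vector of $B\subset\{1,\dots,s\}$.

\begin{thm}\label{thm:interp}
Let $z_1,\dots,z_s\in G$ with $s\geq1$. For $B\subset\{1,\dots,s\}$ put
\[
w_B=\lambda\Bigl(t\Bigl(\sigma\prod_{b\in B}\bigl(1+\det(z_b)^{-1}z_b^2\bigr)\Bigr)\bh\Bigr)\in\F_2^m,
\]
the product being taken in increasing order. Then for each $\delta\in\{0,1\}^s$ there is a series
\[
F_\delta(\br)=\sum_{\bj\in\N^s}4^{|\bj|}\binom{\br}{\bj}C_\delta(\bj),\qquad C_\delta(\bj)\in\Z_2^m,
\]
such that $F_\delta(\Z_2^s)\subset\cX(\bh,\sigma)$ and
\[
C_\delta(1_B)\equiv w_B\pmod2,\qquad C_\delta(0)\equiv C_0(0)+2\sum_b\delta_b(w_{\{b\}}+w_\emptyset)\pmod4 .
\]
\end{thm}
Note that $F_\delta$ is a restricted power series with coefficients in $\Z_2^m$. Its terms with $|\bj|\ge2$ are divisible by $8$ as polynomials in $\br$.
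\begin{proof}
We construct successive multipliers $Q_i=2^{-e_i}\varepsilon_iU_{d_i}$, together with elements $\sigma_i$ and $v_{b,i}$ of $G$. Start from $\sigma_0=\sigma$ and $v_{b,0}=z_b^{-1}$. Write $v^{(j)}$ for $v$ or $v^*$ according as $j$ is even or odd, and put
\[
x_i(\bj)=\sigma_i\,z_1v_{1,i}^{(j_1)}\cdots z_sv_{s,i}^{(j_s)}\in\widetilde G .
\]
At step $i$ let $b\equiv i\pmod s$. Apply Proposition~\ref{prop:step} with the following data:
\begin{itemize}
\item $W$ consists of the coordinates of the $\partial_I\bh$ with $I\subset\{1,\dots,i-1\}$;
\item $M$ is the $i$-th power of four times the product of the primes in $S$ and those used so far;
\item $v=v_{b,i-1}$, and the pairs $(u,w)$ are the parts of the words $x_{i-1}(\bj)$ before and after $v^{(j_b)}$.
\end{itemize}
Put $\sigma_i=\xi\sigma_{i-1}$ and $v_{b,i}=\alpha v\beta$, and leave the other $v_{b',i-1}$ unchanged.

Let $\bj_I\in\N^s$ count the elements of $I$ in each residue class modulo $s$. Then for $I\subset\{1,\dots,i\}$ and all $\bj$,
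\begin{equation}\label{eq:peel}
\lambda\bigl(t(x_i(\bj))\,\partial_I\bh\bigr)=\lambda\bigl(t(x_0(\bj+\bj_I))\,\bh\bigr).
\end{equation}
This follows by induction on $i$. If $i\in I$ we use Proposition~\ref{prop:step}. If $i\notin I$ we use that $\partial_I\bh$ is unramified at the primes dividing $d_i$.

For each $L$ choose a new prime $p_L$ with Frobenius close to $x_L(0)$, and in such a way that $p_L\to n_\sigma$. Then $\varepsilon_i(p_L)=1$ for $i\le L$. So for $I\subset\{1,\dots,L\}$, \eqref{eq:binom} gives
\begin{equation}\label{eq:cube}
2^{-\sum_{i\in I}e_i}\,\bh(d_Ip_L)=\sum_{J\subset I}2^{|J|}(\partial_J\bh)(p_L).
\end{equation}
Fix non-principal ultrafilters on the positive integers and on each residue class modulo $s$. By compactness of $\Z_2^m$ we can define
\[
\Theta(\bj)=\lim_{i_1}\cdots\lim_{i_{|\bj|}}\lim_L\ (\partial_{\{i_1,\dots,i_{|\bj|}\}}\bh)(p_L),
\]
where the first $j_1$ indices run over the class of $1$, the next $j_2$ over the class of $2$, and so on. By \eqref{eq:peel},
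\begin{equation}\label{eq:Theta}
\Theta(\bj)\equiv\lambda\Bigl(t\Bigl(\sigma\prod_{j_b\text{ odd}}\det(z_b)^{-1}z_b^2\Bigr)\bh\Bigr)\pmod 2 .
\end{equation}

Now take the iterated limit of \eqref{eq:cube} over the sets $I$ with $\bj_I=\br\in\N^s$. If $D_b$ denotes the shift in the $b$-th variable, the result is
\[
\Phi(\br)=\sum_{\bj}2^{|\bj|}\binom{\br}{\bj}\Theta(\bj)=\Bigl(\prod_b(1+2D_b)^{r_b}\,\Theta\Bigr)(0).
\]
So $\Phi(\br)$ is a limit of vectors $2^{-e}\bh(n)$ with $e\ge|\br|$ and with $n$ square-free, large and tending to $n_\sigma$. The function $\Phi$ extends continuously to $\Z_2^s$, and each point of $\Z_2^s$ is a limit of points $\br\in\N^s$ with $|\br|\to\infty$. Hence $\Phi(\Z_2^s)\subset\cX(\bh,\sigma)$.

Put $F_\delta(\br)=\Phi(\delta+2\br)$. Since $(1+2D)^2=1+4(D+D^2)$, this has the stated form with
\[
C_\delta(\bj)=\Bigl(\prod_b(1+2D_b)^{\delta_b}(D_b+D_b^2)^{j_b}\,\Theta\Bigr)(0).
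\]
The congruences follow from \eqref{eq:Theta}.
\end{proof}

\section{Forms of $2$-power level}
In this section $S=\{2\}$. Let $c\in G$ be a complex conjugation, and let $\gamma\in G$ have cyclotomic character $\equiv5\pmod8$. For $r=1,3,5,7$ we put $\sigma_r=1,\ \gamma c,\ \gamma,\ c$ respectively, so that $n_{\sigma_r}\equiv r\pmod 8$. Let $\vartheta$ be the indicator function of the odd squares. Modulo $2$ it is the cusp form $\eta(8z)^3$, where $\eta$ now denotes Dedekind's function.

The first step in the next proof follows the description of the mod $2$ Hecke algebra of level one in \cite{N-S, Bellaiche}.

\begin{lem}\label{lem:span}
Let $h\in\cF_S/2\cF_S$ be supported on $n\equiv r\pmod8$ and fixed by all $\det(x)$. If $\lambda(t(\sigma_rz^2)h)=0$ for all $z\in G$, then $h\in\F_2\vartheta$.
\end{lem}
\begin{proof}
By Tate's theorem \cite{Tate}, a semisimple two-dimensional representation of $G$ over $\ov\F_2$ that is unramified at all odd primes is trivial. So every $t(x)$ is nilpotent on $\T h$. By \eqref{eq:CH}, $t$ then factors on $\T h$ through a finite $2$-group unramified at all odd primes. This group is generated by $\gamma$ and $c$, since its Frattini quotient is a quotient of $\Gal(\Q(\mu_8)/\Q)$.

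The trace of a word in two matrices of determinant $1$ is a universal polynomial in their traces and the trace of their product. As $t(c)=0$, the algebra $\T$ acts on $\T h$ through a quotient of $\F_2[X,Y]$, with $X=t(\gamma)$ and $Y=t(\gamma c)$. We may compute the polynomials $t(z)$ using matrices $\gamma,c$ in $\SL_2$ of an algebraic closure of $\F_2(X,Y)$.

Let $R=\F_2[X^2,Y^2]$ and $\mathfrak n=(X^2,Y^2)\subset R$. The linear form $T\mapsto\lambda(Th)$ determines $h$, and it vanishes on $X^aY^b$ unless $5^a3^b\equiv r\pmod 8$. The form attached to $\vartheta$ is the constant term. It is therefore enough to show that the span of the polynomials $t(\sigma_rz^2)$ contains
\[
\mathfrak n,\quad YR,\quad XR,\quad XYR\qquad\text{for }r=1,\ 3,\ 5,\ 7\text{ respectively.}
\]

By \eqref{eq:CH} the span of all $t(z)$ is closed under multiplication, so it contains the ideal $(X,Y)$. Hence the span of the $t(z^2)=t(z)^2$ contains $\mathfrak n$. This is the case $r=1$. The cases $r=3,5$ follow by taking $z=1$ and using
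\[
t(\sigma_rz^2)+t(\sigma_rz^{-2})=t(\sigma_r)t(z)^2 .
\]

For $r=7$ put $f(z)=t(cz^2)=t(cz)t(z)$ and extend $f$ linearly to the group ring. Then $f(z)$ is the trace of the map $A\mapsto c\cdot\Ad(z)A$ on $2\times2$ matrices. If $\tr A=0$, then
\[
(\Ad y+\Ad y^{-1})A=t(y)(yA+Ay)=t(y)^2A+t(y)\tr(yA).
\]
The map $\Ad z-1$ takes values of trace zero and kills scalars. Therefore
\[
f\bigl((z-1)(y+y^{-1})(z-1)\bigr)=t(y)^2f\bigl((z-1)^2\bigr)=t(y)^2f(z^2).
\]
So the span of the values of $f$ contains $Rf(z^2)$ for every $z$. Since $f(\gamma)=XY$, $f(\gamma^2)=X^3Y$ and $f((\gamma c)^2)=XY^3$, it contains $XYR$.
\end{proof}

For $n\equiv r\pmod8$, let $\omega(n)$ be the square root of $n/r$ in $1+4\Z_2$.

\begin{thm}\label{thm:dense}
Let $g_1,\dots,g_m$ be cusp forms of weights $k_i+1/2\ge3/2$, $2$-power level and trivial character, with integer coefficients supported on $n\equiv r\pmod8$. Assume that the functions $\omega^{-k_i}g_i$ are linearly independent over $\Q_2$ on the non-square integers. Then $\Q_2^\times\cdot\cX(\mathbf g,\sigma_r)$ contains a non-empty open subset of $\Q_2^m$, and it equals $\Q_2^m$ if $r=1$ or $7$.

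In particular, as $n$ runs over the square-free integers $\equiv r\pmod8$, the closure of the set of points $(g_1(n):\dots:g_m(n))$ has non-empty interior in $\mathbb P^{m-1}(\Q_2)$. It is the whole space if $r=1$ or $7$.
\end{thm}
\begin{proof}
If $r=1$ we adjoin the form $g_0=\eta(8z)^3$. It has weight $3/2$ and trivial character, and $\omega^{-1}g_0=\vartheta$. Consider the lattice of $\Z_2$-valued functions in the $\Q_2$-span of the $\omega^{-k_i}g_i$, and choose a basis $\sum_iA_{ji}\omega^{-k_i}g_i$. If $r=1$, we take the basis vector with $j=0$ to be $\vartheta$.

Let $\psi_i$ be a function of $2$-power period congruent to $\omega^{-k_i}$ modulo a large power of $2$, and put $h_j=\sum_iA_{ji}\psi_ig_i$ for $1\le j\le m$. These forms lie in $\cF_S$, and their reductions are linearly independent modulo $\F_2\vartheta$. With $\ell^*=\kro{-1}{\ell}\ell$ we have $[\ell]g_i=(\ell^*)^{k_i}g_i$ and $\omega(\ell^2n)=\ell^*\omega(n)$. So by \eqref{eq:comm}, every $\det(x)$ fixes $h_j$ modulo $2$. For non-square $n$ sufficiently near $n_{\sigma_r}$, the vector $\bh(n)$ is a fixed invertible linear transform of $\mathbf g(n)$. It is therefore enough to prove the theorem for $\bh$.

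By Lemma~\ref{lem:span}, we can choose $z_1,\dots,z_s$ such that the vectors $\lambda(t(\sigma_rz_b^2)\bh)$ span $\F_2^m$. In the notation of Theorem~\ref{thm:interp}, $w_\emptyset$ and the $w_{\{b\}}$ then span $\F_2^m$. The restricted power series
\[
\tfrac14\bigl((1+4r_0)F_0(\br)-C_0(0)\bigr)
\]
has integral coefficients and reduces modulo $2$ to $r_0w_\emptyset+\sum_br_bw_{\{b\}}$. By Hensel's lemma it maps $\Z_2^{s+1}$ onto $\Z_2^m$. This gives the first assertion.

If $r=1$ or $7$, then $t(\sigma_r)=0$. So $w_\emptyset=0$, and the $w_{\{b\}}$ span $\F_2^m$. Hence we can choose $\delta$ with $C_\delta(0)\equiv0\pmod4$. By Hensel's lemma again, $F_\delta(\Z_2^s)=4\Z_2^m$.
\end{proof}

We now pass to central values. Let $\chi_d$ be the character of $\Q(\sqrt d)$, and let $f\otimes\chi_d$ denote the primitive twist of $f$. If $f$ has $2$-power level and trivial character, the root number of $f\otimes\chi_d$ depends only on the sign of $d$ and on its class in $\Q_2^\times/\Q_2^{\times2}$. We recall Waldspurger's results in the following form.

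\begin{thm}[Waldspurger \cite{W1,W2}]\label{thm:W}
Let $f$ be a newform of weight $2k$, $2$-power level and trivial character. Suppose that $f\otimes\chi_n$ has root number $+1$ for the positive square-free $n\equiv r\pmod8$. Then $L(f\otimes\chi_n,k)\ne0$ for infinitely many such $n$. Moreover there is a cusp form $g$ of weight $k+1/2$, $2$-power level and trivial character, with algebraic coefficients supported on $n\equiv r\pmod8$, such that
\[
T_{\ell^2}g=\kro{-1}{\ell}^ka_\ell(f)\,g,\qquad g(n)^2=\kappa\,n^{k-1/2}L(f\otimes\chi_n,k)
\]
for all odd primes $\ell$ and all square-free $n\equiv r\pmod 8$, with a constant $\kappa\ne0$.
\end{thm}

The first assertion is in \cite{W2}; see also \cite[Theorem B]{F-H}. The theta lift of a non-vanishing twist is non-zero and unramified at the odd primes. It therefore contains an eigenform of $2$-power level, with some even character $\chi$, that does not vanish on the class of $r$. An even character of $2$-power conductor is a square. So we may twist by a square root of $\chi^{-1}$ and restrict to the class of $r$ to obtain $g$. The formula for $g(n)^2$ is \cite[Corollaire 2]{W1}.

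\begin{thm}\label{thm:main}
Fix $D_0\in\{\pm1,\pm2\}$ and an odd $r$, and let $n$ run over the positive square-free integers $\equiv r\pmod8$. Let $f_1,\dots,f_m$ be distinct newforms of weights $2k_i$, $2$-power level and trivial character, such that every $f_i\otimes\chi_{D_0n}$ has root number $+1$. Then for every non-zero $P\in\C[X_1,\dots,X_m]$ there are infinitely many $n$ with
\[
P\bigl(L(f_1\otimes\chi_{D_0n},k_1),\dots,L(f_m\otimes\chi_{D_0n},k_m)\bigr)\ne0 .
\]
\end{thm}
\begin{proof}
Replacing $f_i$ by $f_i\otimes\chi_{D_0}$, we may assume that $D_0=1$. Let $g_i$ be given by Theorem~\ref{thm:W}. Fix an embedding $\ov\Q\to\ov\Q_2$ and put $b_i=\omega^{-k_i}g_i$. By \eqref{eq:hecke},
\[
b_i(\ell^2n)+\ell^{-1}\kro n\ell b_i(n)+\ell^{-1}b_i(n/\ell^2)=\ell^{-k_i}a_\ell(f_i)\,b_i(n).
\]
These systems of eigenvalues are distinct, by strong multiplicity one. Each $b_i$ is non-zero on the non-square integers, so the $b_i$ are linearly independent there.

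Write the $g_i$ as combinations of forms with integer coefficients supported on the class of $r$. Among these forms choose $g'_1,\dots,g'_{m'}$ such that the functions $\omega^{-k'_j}g'_j$ on the non-squares are a basis of the span of all the functions so obtained. On the non-squares, the $b_i$ are then linearly independent linear forms in the $\omega^{-k'_j}g'_j$. We apply Theorem~\ref{thm:dense} to $\mathbf g'$, noting that $\omega(n)$ converges as $n\to n_{\sigma_r}$. It shows that no non-zero homogeneous polynomial vanishes at all the limits
\[
y=\lim 2^{-e}(b_1(n),\dots,b_m(n)),\qquad e\to\infty,
\]
taken along distinct square-free $n\equiv r\pmod 8$.

Now $L(f_i\otimes\chi_n,k_i)$ is a non-zero constant times the algebraic number $\sqrt n\,b_i(n)^2$. If the theorem is false, then some non-zero polynomial $P$ vanishes at $(\sqrt n\,b_i(n)^2)_i$ for all large $n$. Since these points are algebraic, we may take $P$ to have algebraic coefficients. Let $P_0$ be its non-zero homogeneous part of lowest degree $j$. Divide the relation by $(4^e\sqrt n)^j$ and pass to the limit in $\ov\Q_2$. As $\sqrt n$ is a unit, we obtain $P_0(y_1^2,\dots,y_m^2)=0$ for all the limits $y$. This is a contradiction.
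\end{proof}

\begin{cor}
As $f$ runs over the normalized cuspidal eigenforms of level one and all weights $2k\equiv0\pmod4$, the functions $D\mapsto L(f\otimes\chi_D,k)$ on positive fundamental discriminants are algebraically independent over $\C$. The same holds for the weights $2k\equiv2\pmod4$ and negative discriminants.
\end{cor}

\begin{ex}
Let $g_{13},g_{17},g_{21}$ span the cuspidal Kohnen plus spaces of level $4$ and weights $13/2$, $17/2$, $21/2$. They correspond to the eigenforms of level one and weights $12$, $16$, $20$. By the Kohnen--Zagier formula \cite{K-Z} and the first paragraph of the above proof, their restrictions to $n\equiv1\pmod8$ satisfy the hypothesis of Theorem~\ref{thm:dense}. So the points $(g_{13}(D):g_{17}(D):g_{21}(D))$, with $D\equiv1\pmod8$ fundamental, are dense in $\mathbb P^2(\Q_2)$. In particular the differences between the $2$-adic valuations of the three coefficients can be prescribed at will, although the three eigenforms of level one are congruent modulo $8$.
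\end{ex}

\section{Forms of arbitrary level}
Let $8\mid M$ and let $\mathcal C$ be a coset of the squares in $(\Z/M\Z)^\times$. We call a cusp form $g$ \emph{non-degenerate on $\mathcal C$} if the integers $n\in\mathcal C$ with $g(n)\ne0$ lie in infinitely many classes of $\Q^\times/\Q^{\times2}$. In weight at least $5/2$ this just means that $g$ does not vanish on $\mathcal C$, by a theorem of Vign\'eras \cite{Vigneras}.

\begin{thm}\label{thm:any}
Let $g_i\in S_{k_i+1/2}(\Gamma_0(M),\chi_i)$, $1\le i\le m$, with $k_i\ge1$, be non-degenerate on $\mathcal C$. Then $g_1(n)\cdots g_m(n)\ne0$ for infinitely many square-free $n\in\mathcal C$.
\end{thm}
\begin{proof}
Choose $n_i\in\mathcal C$ with $g_i(n_i)\ne0$ that are multiplicatively independent modulo squares. Choose a prime $p_0\nmid M$ with $\kro{n_i}{p_0}=-1$ for all $i$, and let $S$ be the set of primes dividing $Mp_0$. Let $h_i\neq0$ be the restriction of $g_i$ to the $n\in\mathcal C$ with $\kro n{p_0}=-1$. It is a combination of quadratic twists of $g_i$, and so it still has character $\chi_i$.

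The coefficients generate a finitely generated field, which we embed in a finite extension of $\Q_2$ with ring of integers $\mathcal O$ and uniformizer $\varpi$. Scale $h_i$ so that it lies in $\cF_S\otimes\mathcal O$ and is non-zero modulo $\varpi$. Then $\lambda(t_nh_i)\not\equiv0\pmod\varpi$ for some $n$, which is not a square. Hence $t_n$ lies in the ideal of $\T$ generated by the traces, and by \eqref{eq:CH} this ideal is spanned by the elements $\det(y)t(x)$. Since $\det(y)$ acts on $h_i$ by a scalar, there is $\gamma_i\in G$ with $\lambda(t(\gamma_i)h_i)\not\equiv0\pmod\varpi$.

Put $\sigma=\gamma_1$. By the support condition, the $\gamma_i$ agree on every quadratic field unramified at the primes outside $S$. So in the finite quotient of Lemma~\ref{lem:mod2}(2) we can write $\gamma_i=\sigma\prod_{b\in B_i}z_b^2$, with disjoint non-empty index sets $B_i$. Apply Theorem~\ref{thm:interp} to the coordinates of the $h_i$ in a $\Z_2$-basis of $\mathcal O$. The component of $\sum_{B\subset B_i}w_B$ belonging to $h_i$ is a unit times $\lambda(t(\gamma_i)h_i)$. So the component of $F_0$ belonging to $h_i$ is a non-zero restricted power series over $\mathcal O$. The product of these $m$ series is non-zero, and hence does not vanish at some point of $\Z_2^s$. The theorem now follows from the definition of $\cX(\bh,\sigma)$.
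\end{proof}

Since Theorem~\ref{thm:any} does not require eigenforms, it sharpens the multiplicity one theorem of \cite{B-P} for the minus space $S^-_{k+1/2}(8M')$.

\begin{cor}
Let $M=8M'$ with $M'$ odd and square-free, and let $k\ge2$. Let $g_1,\dots,g_m\in S^-_{k+1/2}(8M')$ be pairwise non-proportional Hecke eigenforms that do not vanish on $\mathcal C$. Then there are square-free $n_1,n_2\in\mathcal C$ such that the numbers $g_i(n_2)^2/g_i(n_1)^2$ are defined, non-zero and pairwise distinct.
\end{cor}
\begin{proof}
Theorem~\ref{thm:any} gives $n_1$, and we may assume that $g_i(n_1)=1$ for all $i$. By \cite{B-P}, the $g_i$ have distinct systems of eigenvalues away from $M$. Hence their restrictions to $\mathcal C$ are linearly independent. Now apply Theorem~\ref{thm:any} to the forms $g_i$ and $g_i\pm g_j$, $i\neq j$.
\end{proof}

\begin{remark}
We expect Theorem~\ref{thm:main} to hold at every level, but we have not proved this. Theorem~\ref{thm:interp} holds in general. What is missing is a substitute for Lemma~\ref{lem:span}, whose proof uses that the Galois group has two generators.
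\end{remark}

\begin{thebibliography}{99}

\bibitem{B-P} E.\ M.\ Baruch and S.\ Purkait, {\em Newforms of half-integral weight: the minus space of $S_{k+1/2}(\Gamma_0(8M))$}, Israel J.\ Math.\ {\bf 232} (2019), 41--73.

\bibitem{Bellaiche} J.\ Bella\"iche, {\em Une repr\'esentation galoisienne universelle attach\'ee aux formes modulaires modulo $2$}, C.\ R.\ Math.\ Acad.\ Sci.\ Paris {\bf 350} (2012), 443--448.

\bibitem{B-T} A.\ Burungale and Y.\ Tian, {\em A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.

\bibitem{Carayol} H.\ Carayol, {\em Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ {\bf 19} (1986), 409--468.

\bibitem{Cipra} B.\ Cipra, {\em On the Niwa--Shintani theta-kernel lifting of modular forms}, Nagoya Math.\ J.\ {\bf 91} (1983), 49--117.

\bibitem{Deligne} P.\ Deligne, {\em Formes modulaires et repr\'esentations $\ell$-adiques}, S\'em.\ Bourbaki, exp.\ 355, Lecture Notes in Math.\ {\bf 179}, Springer, 1971.

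\bibitem{F-H} S.\ Friedberg and J.\ Hoffstein, {\em Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann.\ of Math.\ {\bf 142} (1995), 385--423.

\bibitem{FIMR} J.\ Friedlander, H.\ Iwaniec, B.\ Mazur and K.\ Rubin, {\em The spin of prime ideals}, Invent.\ Math.\ {\bf 193} (2013), 697--749.

\bibitem{Hall} M.\ Hall, {\em The theory of groups}, Macmillan, New York, 1959.

\bibitem{H-K} J.\ Hoffstein and A.\ Kontorovich, {\em The first non-vanishing quadratic twist of an automorphic $L$-series}, arXiv:1008.0839.

\bibitem{Kohnen} W.\ Kohnen, {\em Newforms of half-integral weight}, J.\ Reine Angew.\ Math.\ {\bf 333} (1982), 32--72.

\bibitem{K-Z} W.\ Kohnen and D.\ Zagier, {\em Values of $L$-series of modular forms at the center of the critical strip}, Invent.\ Math.\ {\bf 64} (1981), 175--198.

\bibitem{Li} X.\ Li, {\em Moments of quadratic twists of modular $L$-functions}, Invent.\ Math.\ {\bf 237} (2024), 697--733.

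\bibitem{L-R} W.\ Luo and D.\ Ramakrishnan, {\em Determination of modular forms by twists of critical $L$-values}, Invent.\ Math.\ {\bf 130} (1997), 371--398.

\bibitem{Morishita} M.\ Morishita, {\em Knots and primes}, Universitext, Springer, 2012.

\bibitem{N-S} J.-L.\ Nicolas and J.-P.\ Serre, {\em Formes modulaires modulo $2$: structure de l'alg\`ebre de Hecke}, C.\ R.\ Math.\ Acad.\ Sci.\ Paris {\bf 350} (2012), 449--454.

\bibitem{Niwa} S.\ Niwa, {\em Modular forms of half integral weight and the integral of certain theta-functions}, Nagoya Math.\ J.\ {\bf 56} (1975), 147--161.

\bibitem{O-S} K.\ Ono and C.\ Skinner, {\em Non-vanishing of quadratic twists of modular $L$-functions}, Invent.\ Math.\ {\bf 134} (1998), 651--660.

\bibitem{OpenAI} OpenAI, {\em Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint (2026), github.com/openai/math.

\bibitem{Serre} J.-P.\ Serre, {\em Divisibilit\'e de certaines fonctions arithm\'etiques}, Enseign.\ Math.\ {\bf 22} (1976), 227--260.

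\bibitem{S-S} J.-P.\ Serre and H.\ M.\ Stark, {\em Modular forms of weight $1/2$}, Lecture Notes in Math.\ {\bf 627}, Springer, 1977, 27--67.

\bibitem{Shimura} G.\ Shimura, {\em On modular forms of half integral weight}, Ann.\ of Math.\ {\bf 97} (1973), 440--481.

\bibitem{Smith1} A.\ Smith, {\em $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem{Smith2} A.\ Smith, {\em The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv:2503.17619.

\bibitem{Tate} J.\ Tate, {\em The non-existence of certain Galois extensions of $\Q$ unramified outside $2$}, Contemp.\ Math.\ {\bf 174} (1994), 153--156.

\bibitem{Vigneras} M.-F.\ Vign\'eras, {\em Facteurs gamma et \'equations fonctionnelles}, Lecture Notes in Math.\ {\bf 627}, Springer, 1977, 79--103.

\bibitem{W1} J.-L.\ Waldspurger, {\em Sur les coefficients de Fourier des formes modulaires de poids demi-entier}, J.\ Math.\ Pures Appl.\ (9) {\bf 60} (1981), 375--484.

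\bibitem{W2} J.-L.\ Waldspurger, {\em Correspondances de Shimura et quaternions}, Forum Math.\ {\bf 3} (1991), 219--307.

\bibitem{Sim} {\em Goldfeld's conjecture implies simultaneous non-vanishing}, arXiv:2612.09182.

\bibitem{Mahl} {\em $2$-adic divisibility of half-integral weight modular forms and Mahlburg's conjecture}, arXiv:2612.38939.

\end{thebibliography}
\end{document}
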